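# The sharp $A_2$ exponent for rough singular integrals is $3/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_\Omega$ be a homogeneous singular integral on $\mathbb R^d$, $d\ge2$, with bounded angular part. We prove that $T_\Omega$, its maximal truncation, and the $r$-variation ($r>2$) of its sharp truncations have norm $O([w]_{A_2}^{3/2})$ on $L^2(w)$, and that the exponent $3/2$ is optimal. This improves the quadratic bound of Hytönen, Roncal and Tapiola and disproves their conjectured linear bound. We also show that the linear bound holds for a class of non-Dini kernels in which $(1,1)$ sparse domination fails.

## 1. Introduction

Let $d\ge2$, let $\Omega\in L^\infty(S^{d-1})$ have mean zero, and put $K(y)=\Omega(y/|y|)|y|^{-d}$. Define
$$T_{a,b}f(x)=\int_{a<|y|\le b}K(y)f(x-y)\,dy,\qquad T_\Omega f=\lim_{a\to0,\ b\to\infty}T_{a,b}f,$$
$$T^\sharp_\Omega f=\sup_{a<b}|T_{a,b}f|,\qquad V_rf=\sup_{t_0<\dots<t_n}\Big(\sum_i|T_{t_{i-1},t_i}f|^r\Big)^{1/r}.$$
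Thus $|T_\Omega f|\le T^\sharp_\Omega f\le V_rf$. We write $\langle f\rangle_Q$ for the average over a cube, $M$ for the Hardy–Littlewood maximal operator, and
$$[w]_{A_p}=\sup_Q\langle w\rangle_Q\langle w^{1-p'}\rangle_Q^{p-1},\quad [w]_{A_1}=\Big\|\frac{Mw}w\Big\|_\infty,\quad [w]_{A_\infty}=\sup_Q\frac1{w(Q)}\int_QM(1_Qw).$$
An operator $T$ has a *$(1,s)$ sparse bound* with constant $C$ if
$$|\langle Tf,g\rangle|\le C\sup_{\mathcal S}\sum_{Q\in\mathcal S}\langle|f|\rangle_Q\langle|g|^s\rangle_Q^{1/s}|Q|,$$
where $\mathcal S$ runs over families of cubes having pairwise disjoint subsets of at least half their measure.

### Previous results

For Calderón–Zygmund operators the $L^2(w)$ norm is $O([w]_{A_2})$. This is Hytönen's $A_2$ theorem [Hy]. Sparse domination extends it to Dini kernels (Lacey [La]) and, given the unweighted estimate, to sharp variational truncations (de França Silva and Zorin-Kranich [FZ]).

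For merely bounded $\Omega$, weighted boundedness is due to Duoandikoetxea and Rubio de Francia [DR]. The question of the sharp dependence on $[w]_{A_2}$ was raised in 2011; see [HRT]. To our knowledge, the best previous results are these.

* Hytönen, Roncal and Tapiola [HRT] proved $\|T_\Omega\|_{L^2(w)}\lesssim[w]_{A_2}^2$ and conjectured a linear bound.
* Conde-Alonso, Culiuc, Di Plinio and Ou [CCDO] proved a $(1,s)$ sparse bound with constant $O(s')$. Whether this growth is sharp was left open; see [Le1].
* Li, Pérez, Rivera-Ríos and Roncal [LPRR] obtained $[w]_{A_p}^{p'}$ on $L^p(w)$, and $[w]_{A_1}^2\log(1+[w]_{A_1})$ for the weak type $(1,1)$.
* Di Plinio, Hytönen and Li [DHL] proved the quadratic bound for $T_\Omega^\sharp$, and Wu [Wu] proved the $(1,s)$ sparse bound for it. Lerner [Le2] showed that the quadratic bound is sharp for $M\circ T_\Omega$.
* Chen, Hong and Li [CHL] proved $\|V_r\|_{L^2(w)}\lesssim[w]_{A_2}^{2+1/r}$.

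### New results

**Theorem A.** *For $r>2$ and $w\in A_2$,*
$$\|V_rf\|_{L^2(w)}\le C_{d,r}\|\Omega\|_\infty\,[w]_{A_2}^{1/2}\max\big([w]_{A_\infty},[w^{-1}]_{A_\infty}\big)\,\|f\|_{L^2(w)}.$$
*In particular $T_\Omega$, $T_\Omega^\sharp$ and $V_r$ have norm $O(\|\Omega\|_\infty[w]_{A_2}^{3/2})$ on $L^2(w)$.*

**Theorem B.** *For every $d\ge2$ there is a single bounded, even, mean zero $\Omega$ with the following properties.*

1. *For $1<p<\infty$ and arbitrarily large $N$ there is a weight with $[w]_{A_p}\lesssim N$ and*
$$\|T_\Omega\|_{L^p(w)}\gtrsim N^{1+\frac1{p(p-1)}}.$$
*For $p\ge2$ the same holds for the weak type norm. In particular, the exponent $3/2$ in Theorem A is sharp.*
2. *For arbitrarily large $N$ there is a weight with $[w]_{A_1}\lesssim N$ and $\|T_\Omega\|_{L^1(w)\to L^{1,\infty}(w)}\gtrsim N^2$.*
3. *$T_\Omega$ has no $(1,1)$ sparse bound, and its $(1,s)$ sparse constant is $\gtrsim s'$ as $s\to1$.*

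So the Calderón–Zygmund exponent $\max(1,\frac1{p-1})$ fails for every $p$. The constant in [CCDO] is sharp, and the $A_1$ bound in [LPRR] is sharp up to the logarithm.

For $\beta>0$ let $\mathcal C_\beta$ be the Banach space of continuous mean zero $\Omega$ with finite norm
$$\|\Omega\|_\infty+\sup_{\theta\ne\theta'}|\Omega(\theta)-\Omega(\theta')|\log^\beta(4/|\theta-\theta'|).$$
The Dini condition corresponds to $\beta>1$. The linear $A_2$ bound has a different threshold.

**Theorem C.** *If $\Omega\in\mathcal C_\beta$, then*
$$\|T^\sharp_\Omega\|_{L^2(w)}\lesssim\begin{cases}[w]_{A_2},&\beta>1/2,\\ [w]_{A_2}\log(e[w]_{A_2}),&\beta=1/2,\\ [w]_{A_2}^{3/2-\beta},&\beta<1/2.\end{cases}$$
*For $\beta<1/2$ the exponent is optimal, even for $T_\Omega$. For every $\beta<1$ there is $\Omega\in\mathcal C_\beta$ such that $T_\Omega$ has no $(1,1)$ sparse bound.*

Extrapolation [Du] turns Theorem A into the bound $[w]_{A_p}^{\frac32\max(1,\frac1{p-1})}$ on $L^p(w)$. We do not determine the sharp exponent for $p\ne2$, or whether the logarithm at $\beta=1/2$ is needed.

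### The idea

As in [HRT], we split the operator into parts that resolve $S=1,2,4,\dots$ generations below the scale of the kernel. Only $S\lesssim[w]_{A_2}$ matters. Sparse domination bounds each part by $S[w]_{A_2}$. We prove $\sqrt S\,[w]_{A_2}$.

The gain comes from a single-scale form of Seeger's estimate [Se]. If $w$ is spread out for $s$ generations below a cube, then the operator on that cube essentially sees only the part of $w^{-1}$ whose density has grown by a factor $2^{cs}$. That part has relative mass $O(H/s)$, where $H$ is an entropy. These entropies telescope.

## 2. Notation and standard tools

We may assume that all functions are real and that $\|\Omega\|_\infty\le1$. In Sections 2–6,
$$\sigma=w^{-1},\qquad A=[w]_{A_2},\qquad W=\max([w]_{A_\infty},[\sigma]_{A_\infty}),$$
so $1\le W\lesssim A$. Implicit constants never depend on the weight or on the integers $s,S$.

Let $\mathcal D=\bigcup_k\mathcal D_k$ be a dyadic grid, where the cubes of $\mathcal D_k$ have side $2^{-k}$. The *depth $s$ subcubes* of $I\in\mathcal D_k$ are the cubes of $\mathcal D_{k+s}$ inside $I$. The function $E_I^sf$ equals $\langle f\rangle_L$ on each such subcube $L$ and vanishes off $I$. We write $\langle g\rangle_I^\mu=\mu(I)^{-1}\int_Ig\,d\mu$. For $b$ supported in $I$ put
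$$\|b\|_{(s)}=\big\|E_I^s|b|\big\|_\infty^{1/2}\,\|b\|_1^{1/2}.$$
If $|I|=1$, then $\|b\|_1\le\min(\|b\|_2,\|b\|_{(s)})$.

For a sequence $(u_k)$ let
$$\operatorname{Var}_r(u_k)=\sup\Big(\sum_i\Big|\sum_{k\in Z_i}u_k\Big|^r\Big)^{1/r},$$
with the supremum over finite families of disjoint finite intervals $Z_i\subset\mathbb Z$. For a family of operators $T=(T_I)_{I\in\mathcal D}$ put
$$\mathcal V[T]f=\operatorname{Var}_r\Big(\sum_{I\in\mathcal D_k}T_If\Big).$$

We use the following known results.

**(F1) Reverse Hölder inequality** [HP]. We have $\langle w^{1+\delta}\rangle_Q\le4\langle w\rangle_Q^{1+\delta}$ for $0\le\delta\le c_d/[w]_{A_\infty}$.

**(F2) Carleson's lemma.** Let $\alpha_I,c_I\ge0$, with $\sum_{I\subset R}\alpha_I\le C_0\mu(R)$ for all $R\in\mathcal D$. Then $\sum\alpha_Ic_I\le C_0\int\sup_Ic_I1_I\,d\mu$. In particular $\sum\alpha_I|\langle g\rangle_I^\mu|^2\le4C_0\|g\|^2_{L^2(\mu)}$.

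**(F3) Bilinear embedding** [NTV1, LSU]. Let $\lambda_P\ge0$ satisfy
$$\Big\|\sum_{P\subset R}\frac{\lambda_P}{w(P)}1_P\Big\|_{L^2(w)}^2\le C_0\,\sigma(R)\qquad(R\in\mathcal D),$$
and the same with $w,\sigma$ interchanged. Then
$$\sum_P\lambda_P\langle|g|\rangle_P^\sigma\langle|\varphi|\rangle_P^w\lesssim C_0^{1/2}\|g\|_{L^2(\sigma)}\|\varphi\|_{L^2(w)}.$$

**(F4) Lépingle's inequality** [Lé]. For martingale differences $u_k$ in $L^2(\mu)$ and $r>2$, we have $\|\operatorname{Var}_r(u_k)\|_{L^2(\mu)}^2\le C_r\sum\|u_k\|_{L^2(\mu)}^2$.

The next lemma is the interpolation step of [HRT].

**Lemma 1.** *Let $G$ be a pointwise supremum of moduli of countably many linear operators, and let $S\ge1$, $\epsilon>0$. Suppose that $\|G\|_{L^2}\lesssim S2^{-\epsilon S}$, and that $\|G\|_{L^2(w)}\lesssim A^{1/2}(S+\sqrt{SW})$ for all $w\in A_2$. Then, with $c=c(d,\epsilon)>0$,*
$$\|G\|_{L^2(w)}\lesssim(ASW)^{1/2}\,2^{-cS/W}.$$

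*Proof.* Let $\delta=c_d/(2W)$ and $p=(1+2\delta)/(1+\delta)$. By (F1), $[w^{1+\delta}]_{A_2}\le16A^{1+\delta}$ and
$$\langle M(1_Qw^{1+\delta})\rangle_Q\lesssim p'\langle w^{1+2\delta}\rangle_Q^{1/p}\lesssim W\langle w^{1+\delta}\rangle_Q .$$
The same holds for $\sigma$, so both $A_\infty$ constants associated with $w^{1+\delta}$ are $O(W)$. Interpolate the linearizations of $G$ with change of measure [SW] between $L^2$ and $L^2(w^{1+\delta})$. This gives the bound $A^{1/2}(S+\sqrt{SW})2^{-\epsilon S\delta/(1+\delta)}$, which implies the claim. ∎

## 3. Packing estimates

For $I\in\mathcal D$ and $s\ge1$ define
$$\rho_I^s=\frac{E_I^s\sigma}{\langle\sigma\rangle_I},\qquad \nu_I^s=\frac{E_I^sw}{\langle w\rangle_I},\qquad B_I^s=\{\nu_I^s>2\},\qquad a_I=(\langle w\rangle_I\langle\sigma\rangle_I)^{1/4}\le A^{1/4},$$
$$h_I^s=\Big\langle\big(\sqrt{\rho_I^s}-1\big)^2+\big(\sqrt{\nu_I^s}-1\big)^2\Big\rangle_I,\qquad H_I^s=\langle\rho_I^s\log\rho_I^s\rangle_I .$$
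For $\rho\in\{\rho_I^s,\nu_I^s\}$ and $\Lambda\ge1$, pointwise comparison and Cauchy–Schwarz give
$$\langle\rho1_{\rho>2}\rangle_I\lesssim h_I^s,\qquad\langle(\rho-1)^21_{\rho\le\Lambda}\rangle_I\le4\Lambda h_I^s,\qquad\langle|\rho-1|\rangle_I\le2\sqrt{h_I^s}.\tag{1}$$
In particular $w(B_I^s)\lesssim h_I^sw(I)$. Since $\rho\log\rho-\rho+1\ge0$, we also have
$$\langle\rho_I^s1_{\rho_I^s>\Lambda}\rangle_I\le\frac{H_I^s}{\log\Lambda-1}\qquad(\Lambda\ge3).\tag{2}$$

Parts (a) and (c) below are multi-step versions of inequalities of Beznosova [Be] and of Fefferman, Kenig and Pipher [FKP].

**Lemma 2.** *For every $R\in\mathcal D$:*

(a) $\sum_{I\subset R}a_Ih_I^s|I|\le4s\,a_R|R|$;

(b) $\sum_{I\subset R}a_Ih_I^s\sigma(I)\lesssim sA^{1/4}W\sigma(R)$;

(c) $\sum_{I\subset R}H_I^s\sigma(I)\lesssim sW\sigma(R)$;

(d) $\int_R\big(\sup_jE_R^j\sigma\big)\,w\le4A|R|$.

*Proof.* (a) Since $\rho_I^s$ and $\nu_I^s$ have mean one,
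$$\langle(\rho_I^s\nu_I^s)^{1/4}\rangle_I\le\tfrac12\big\langle\sqrt{\rho_I^s}+\sqrt{\nu_I^s}\big\rangle_I=1-\tfrac14h_I^s.$$
Put $m_j=\int(E_R^jw\,E_R^j\sigma)^{1/4}$. The cubes of depth $j$ in $R$ therefore contribute at most $4(m_j-m_{j+s})$. Sum in $j$ and use $0\le m_j\le m_0=a_R|R|$.

(b) Apply (F2) with Lebesgue measure and $c_I=\langle\sigma\rangle_I$, using (a).

(c) Put $n_j=\int_RE_R^j\sigma\,\log(E_R^j\sigma/\langle\sigma\rangle_R)\ge0$. The cubes of depth $j$ contribute exactly $n_{j+s}-n_j$. With $\delta=c_d/W$, Jensen's inequality and (F1) give
$$n_j\le\sigma(R)\,\delta^{-1}\log\big\langle(E_R^j\sigma/\langle\sigma\rangle_R)^{1+\delta}\big\rangle_R\lesssim W\sigma(R).$$
Now sum in $j$.

(d) Starting from $R$, repeatedly select the maximal subcubes on which the average of $\sigma$ has more than doubled. The selected cubes $Q$, including $R$, satisfy $\sum|Q|\le2|R|$ and $\sup_jE_R^j\sigma\le2\sum\langle\sigma\rangle_Q1_Q$. Finally $\langle\sigma\rangle_Qw(Q)\le A|Q|$. ∎

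Since $\langle\sigma\rangle_Iw(I)=a_I^4|I|$, parts (a) and (b) give
$$\sum_{J\subset L}\langle\sigma\rangle_Jh_J^sw(J)\le4sA^{3/4}a_L|L|\le4sA|L|,\tag{3}$$
$$\sum_{I\subset R}\langle\sigma\rangle_I^2h_I^sw(I)\lesssim sAW\sigma(R).\tag{4}$$

**Lemma 3.** *For every $R\in\mathcal D$,*
$$\Big\|\sum_{I\subset R}\langle\sigma\rangle_Ih_I^s1_I\Big\|_{L^2(w)}^2+\Big\|\sum_{I\subset R}\langle\sigma\rangle_I1_{B_I^s}\Big\|_{L^2(w)}^2\lesssim s^2AW\sigma(R).$$

*Proof.* Expand each square over pairs $J\subset I$. By (3), the first is $\lesssim sA^{3/4}\sum_Ia_Ih_I^s\sigma(I)$, and Lemma 2(b) applies.

In the second, by Cauchy–Schwarz, the pairs in which $J$ has depth less than $s$ in $I$ contribute at most $2s\sum_I\langle\sigma\rangle_I^2w(B_I^s)$. Here (4) applies.

In any other contributing pair, $J$ lies in a depth $s$ subcube $L\subset B_I^s$. On $B_I^s$ we have $(\rho\nu)^{1/4}\le\rho1_{\rho>2}+\nu1_{\nu>2}$, where $\rho=\rho_I^s$ and $\nu=\nu_I^s$. So (1) gives $\sum_La_L|L|\lesssim a_Ih_I^s|I|$. By (3), these pairs contribute $\lesssim sA^{3/4}\sum_Ia_Ih_I^s\sigma(I)$, as before. ∎

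## 4. The main dyadic estimate

Fix $0<\gamma\le1/16$ and an integer $S\ge1$. A family $U=(U_I)$ is *admissible of depth $S$* if every $U_I$ and every adjoint $U_I^*$ has the following properties.

* **(U1)** The kernel is supported in $I\times I$ and bounded by $|I|^{-1}$. Moreover $U_I=E_I^SU_IE_I^S$ and $U_I1_I=0$.
* **(U2)** $\|U_Ib\|_2\le2^{-2\gamma S}\|b\|_2$.
* **(U3)** $\|U_Ib\|_2\le2^{-2\gamma s}\|b\|_{(s)}$ for $b\in L^1(I)$ and $0\le s\le S$.

**Proposition 4.** *For an admissible family, $\|\mathcal V[U]\|_{L^2(w)}\lesssim(ASW)^{1/2}2^{-cS/W}$.*

By Fatou's lemma we may assume that only finitely many $U_I$ are nonzero.

### 4.1. One cube

Put $q=\lceil\sqrt S\rceil$ and $\eta=2^{-\gamma q}$, so that $S^2\eta\lesssim1$. For $x\in I$ define
$$s_I(x)=\max\big\{0\le s\le S:\ E_I^sw(x)\le2^{1+\gamma s}\langle w\rangle_I\big\},\qquad \tau_I(x)=\min\Big(1,\frac{H_I^S}{1+s_I(x)}\Big),$$
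and let $\tau_I=0$ off $I$. Thus $s_I$ is the last depth at which $w$ is spread out. It is constant on the depth $S$ subcubes of $I$.

**Lemma 5.** *There are functions $e_I\ge0$, supported in $I$, with $\int e_I^2w\lesssim\eta h_I^Sw(I)$ and*
$$|U_I\sigma|\lesssim\langle\sigma\rangle_I\big(\tau_I+1_{B_I^q}+e_I\big).\tag{5}$$
*Moreover,*
$$\Big|\int U_I\sigma\cdot w\Big|\lesssim\int z_Iw,\qquad\text{where}\quad z_I=\langle\sigma\rangle_I\Big(\tau_I1_{B_I^S}+(h_I^q+\eta h_I^S)1_I\Big).\tag{6}$$

*Proof.* The argument does not use the relation $\sigma=w^{-1}$, so we may normalize $|I|=\langle\sigma\rangle_I=\langle w\rangle_I=1$. We drop the index $I$ where convenient and write $\rho=\rho^S$, $\nu=\nu^S$, $h=h^S$. By (U1), $U\sigma=U(\rho-1)$ and $|U\sigma|\le1$.

For $q\le s\le S$ let $g_s=(\rho-1)1_{\{\rho\le3\cdot2^{\gamma s}\}}$. By (2),
$$|U(\rho-1-g_s)|\le\int\rho1_{\{\rho>3\cdot2^{\gamma s}\}}\lesssim\min\Big(1,\frac{H^S}{1+s}\Big).$$
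Off $B^q$ we have $s_I\ge q$. Hence (5) holds with
$$e=\sum_{s=q}^S|Ug_s|\,1_{\{s_I=s\}}.$$

Let $Z\subset I$ be measurable and put $b=\operatorname{sgn}(Ug_s)\,w\,1_{Z\cap\{s_I=s\}}$. This function lives on depth $s$ subcubes where $E^sw\le2^{1+\gamma s}$. So $\|b\|_{(s)}^2\le2^{1+\gamma s}w(Z)$. By (1), $\|g_s\|_2^2\lesssim2^{\gamma s}h$. Therefore (U3) for $U^*$ gives
$$\int_{Z\cap\{s_I=s\}}|Ug_s|\,w=\langle g_s,U^*b\rangle\lesssim2^{-\gamma s}\big(h\,w(Z)\big)^{1/2}.$$
Summing over $s\ge q$,
$$\int_Ze\,w\lesssim\eta\big(h\,w(Z)\big)^{1/2}.\tag{7}$$
Also $\|e\|_\infty\le\|\rho-1\|_1\le2\sqrt h$. Taking $Z=I$ gives $\int e^2w\lesssim\eta h$.

For (6), note that $\int U\sigma\cdot w=\int U\sigma\cdot(\nu-1)$. The integral over $B^S$ is at most $\int_{B^S}|U\sigma|\nu=\int_{B^S}|U\sigma|w$ in absolute value. By (5), (7) and (1), this is
$$\lesssim\int_{B^S}\tau w+h^q+\eta h.$$
What remains is $\langle U(\rho-1),\tilde\nu\rangle$, where $\tilde\nu=(\nu-1)1_{\nu\le2}$. Here $|\tilde\nu|\le1$ and $\|\tilde\nu\|_2^2\lesssim h$. Split $\rho-1=b_1+b_2+b_3$ by restricting it to the sets
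$$\{\rho\le2\},\qquad\{\rho>2,\ \rho^q\le2\},\qquad\{\rho>2,\ \rho^q>2\},$$
where $\rho^q=\rho_I^q$ is the density at depth $q$. By (1),
$$\|b_1\|_2^2\lesssim h,\qquad\|b_2\|_{(q)}^2\lesssim h,\qquad\|b_3\|_1\le\int\rho^q1_{\rho^q>2}\lesssim h^q.$$
Applying (U2), (U3) and (U1), respectively, bounds the three pairings by constant multiples of $\eta h$, $\eta h$ and $h^q$. ∎

### 4.2. Testing conditions

We first claim that
$$\int_I\frac1{1+s_I}\sum_{j=0}^SE_I^j\sigma\cdot w\lesssim A|I|.\tag{8}$$
The terms with $j\le s_I(x)$ contribute at most $\int_I(\sup_jE_I^j\sigma)w$, and Lemma 2(d) applies. If $j>s_I(x)$, then $x$ lies in a depth $j$ subcube $J$ with $\langle w\rangle_J>2^{\gamma j}\langle w\rangle_I$. Such cubes have total measure at most $2^{-\gamma j}|I|$, and each contributes at most $\langle\sigma\rangle_Jw(J)\le A|J|$. Summing in $j$ proves (8).

Now group the scales into blocks of length $S$. Below, $P$ ranges over $\bigcup_m\mathcal D_{mS}$, and $\mathcal B(P)$ is the set of subcubes of $P$ of depth $0,\dots,S-1$. Put
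$$U_{[P]}=\sum_{I\in\mathcal B(P)}U_I,\qquad \mathcal U_Pf=\sum_{I\in\mathcal B(P)}|U_If|,\qquad\lambda_P=\sum_{I\in\mathcal B(P)}\Big|\int U_I\sigma\cdot w\Big|.$$

**Lemma 6.** *For every $R\in\mathcal D$,*
$$\sum_{P\subset R}\|\mathcal U_P\sigma\|_{L^2(w)}^2\lesssim SAW\sigma(R),\tag{9}$$
$$\Big\|\sum_{P\subset R}\frac{\lambda_P}{w(P)}1_P\Big\|_{L^2(w)}^2\lesssim SAW\sigma(R).\tag{10}$$
*Both remain true when $(U,\sigma,w)$ is replaced by $(U^*,w,\sigma)$. This replacement leaves $\lambda_P$ unchanged.*

*Proof.* The hypotheses are symmetric, so it suffices to prove (9) and (10).

For (9), insert (5). In the $\tau$ term, expand the square over $J\subset I$ and use $\tau_J\le1$ and $\tau_I\le H_I^S/(1+s_I)$. By (8) and Lemma 2(c),
$$\sum_{P\subset R}\Big\|\sum_{I\in\mathcal B(P)}\langle\sigma\rangle_I\tau_I\Big\|_{L^2(w)}^2\lesssim A\sum_{I\subset R}H_I^S\sigma(I)\lesssim SAW\sigma(R).$$
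By Lemma 3, the sets $B_I^q$ contribute $O(q^2AW\sigma(R))$. By Cauchy–Schwarz and (4), the errors $e_I$ contribute at most
$$S\sum_{I\subset R}\langle\sigma\rangle_I^2\int e_I^2w\lesssim S^2\eta\,AW\sigma(R).$$
This proves (9).

For (10), let $\varphi\ge0$ and let $M_w$ be the dyadic maximal operator with respect to $w$. By (6),
$$\sum_{P\subset R}\lambda_P\langle\varphi\rangle_P^w\lesssim\int\sum_{I\subset R}z_I\cdot M_w\varphi\cdot w.$$
Since $\|M_w\|_{L^2(w)}\le2$, it suffices to show $\|\sum_{I\subset R}z_I\|^2_{L^2(w)}\lesssim SAW\sigma(R)$. Lemma 3 handles $h_I^q+\eta h_I^S$, because $q^2+\eta^2S^2\lesssim S$. The remaining part has squared norm at most
$$2\sum_{I\subset R}\langle\sigma\rangle_IH_I^S\int_I\frac1{1+s_I}\sum_{J\subset I}\langle\sigma\rangle_J1_{B_J^S}\,w .$$
By Lemma 2(c), it is enough to bound the integral by $CA|I|$.

The cubes $J$ of depth at most $S$ are covered by (8). Every other $J$ lies in a depth $S$ subcube $L$, on which $s_I$ is constant. By (3), $\sum_{J\subset L}\langle\sigma\rangle_Jw(B_J^S)\lesssim SA|L|$. Since $|\{s_I<S\}|\le2^{-\gamma S}|I|$, these cubes contribute
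$$\lesssim SA\int_I\frac{dx}{1+s_I}\le SA\Big(\frac1S+2^{-\gamma S}\Big)|I|\lesssim A|I|.\qquad∎$$

### 4.3. Proof of Proposition 4

The passage from testing conditions to norm bounds is in the spirit of [NTV2]. Put $\Gamma=A^{1/2}(S+\sqrt{SW})$ and write $f=g\sigma$, normalized by $\|f\|_{L^2(w)}=\|g\|_{L^2(\sigma)}=1$.

Let $d_P$ equal $\langle g\rangle_L^\sigma-\langle g\rangle_P^\sigma$ on each depth $2S$ subcube $L$ of $P$, and $0$ off $P$. Martingale orthogonality gives $\sum_P\|d_P\|^2_{L^2(\sigma)}\le2$. By (U1),
$$U_If=\langle g\rangle_P^\sigma\,U_I\sigma+U_I(d_P\sigma)\qquad(I\in\mathcal B(P)).\tag{11}$$
The kernel bound gives $\|U_I(d_P\sigma)\|_{L^2(w)}\le A^{1/2}\|1_Id_P\|_{L^2(\sigma)}$. Summing over the $S$ generations in the block,
$$\|\mathcal U_P(d_P\sigma)\|_{L^2(w)}\le SA^{1/2}\|d_P\|_{L^2(\sigma)}.$$
Together with (9) and (F2), this yields
$$\sum_P\|\mathcal U_Pf\|_{L^2(w)}^2\lesssim\Gamma^2.\tag{12}$$

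Next let $\varphi\ge0$ with $\|\varphi\|_{L^2(w)}=1$. By (11),
$$\sum_P\langle\varphi\rangle_P^w\Big|\int U_{[P]}f\cdot w\Big|\le\sum_P\lambda_P\langle|g|\rangle_P^\sigma\langle\varphi\rangle_P^w+\sum_P\langle\varphi\rangle_P^w\,\|U_{[P]}^*w\|_{L^2(\sigma)}\|d_P\|_{L^2(\sigma)}.$$
The first sum is $O(\Gamma)$ by (10), its dual, and (F3). The second is $O(\Gamma)$ by Cauchy–Schwarz, the dual of (9), and (F2). Thus
$$\Big\|\sum_P\big|\langle U_{[P]}f\rangle_P^w\big|1_P\Big\|_{L^2(w)}\lesssim\Gamma.\tag{13}$$

Set
$$y_m=\sum_{P\in\mathcal D_{mS}}\big(U_{[P]}f-\langle U_{[P]}f\rangle_P^w1_P\big).$$
An interval of scales consists of whole blocks and at most two partial blocks. Therefore
$$\mathcal V[U]f\le\operatorname{Var}_r(y_m)+\sum_P\big|\langle U_{[P]}f\rangle_P^w\big|1_P+2\Big(\sum_P(\mathcal U_Pf)^2\Big)^{1/2}.$$
Each $y_m$ is constant on the cubes of $\mathcal D_{(m+2)S}$ and has $w$-mean zero on those of $\mathcal D_{mS}$. So the even and odd subsequences are martingale differences for the measure $w\,dx$. Now (F4), (12) and (13) give $\|\mathcal V[U]\|_{L^2(w)}\lesssim\Gamma$.

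Finally consider Lebesgue measure. For $k$ in a fixed residue class mod $S$, the functions $\sum_{I\in\mathcal D_k}U_If$ are martingale differences. Since $U_If=U_I(E_I^S-E_I^0)f$, property (U2) shows that their squared norms sum to at most $2^{-4\gamma S}\|f\|_2^2$. By (F4), $\|\mathcal V[U]\|_{L^2}\lesssim S2^{-2\gamma S}$. Lemma 1 completes the proof. ∎

## 5. Summing over depths

Call a family $T=(T_I)$ *regular* if every $T_I$ and every $T_I^*$ has kernel supported in $I\times I$ and bounded by $|I|^{-1}$, annihilates $1_I$, and satisfies
$$\|T_Ib\|_2\le2^{-4\gamma s}\min(\|b\|_2,\|b\|_{(s)})\qquad\text{if }b\in L^2(I),\ s\ge0,\ E_I^sb=0.\tag{14}$$

**Proposition 7.** *For a regular family and bounded, compactly supported $f$,*
$$\|\mathcal V[T]f\|_{L^2(w)}\lesssim A^{1/2}W\|f\|_{L^2(w)}.$$
*If in addition the kernel of $T_I$ has Lipschitz constant at most $L|I|^{-1-1/d}$, where $L\ge2$, then $A^{1/2}W$ can be replaced by $\big(AW\min(W,\log L)\big)^{1/2}$.*

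*Proof.* For $S=1,2,4,\dots$ put $S'=\lfloor S/2\rfloor$ and, omitting the index $I$,
$$U^S=E^STE^S-E^{S'}TE^{S'}=(E^S-E^{S'})TE^S+E^{S'}T(E^S-E^{S'}).$$
By (14), $\|U^S\|_{L^2}\lesssim2^{-2\gamma S}$. Since $E^0TE^0=0$, we have $T=\sum_SU^S$. Up to a constant factor, (U1) and (U2) hold.

For (U3), write $b=E^sb+(b-E^sb)$. The first part is handled by (U2), as $\|E^sb\|_2\le\|b\|_{(s)}$. For $j\in\{S,S'\}$, the function $b'=E^j(b-E^sb)$ satisfies $E^sb'=0$ and $\|b'\|_{(s)}\le2\|b\|_{(s)}$. So (14) handles the second part. The adjoints are treated in the same way.

Proposition 4 now gives the bound
$$\sum_{S=1,2,4,\dots}(ASW)^{1/2}2^{-cS/W}\lesssim A^{1/2}W.$$
In the Lipschitz case, the kernel of $U_I^S$ is $O(2^{-S/4}|I|^{-1})$ once $S\ge4\log_2L$. Since $2\gamma\le1/8$, a constant multiple of $2^{S/8}U^S$ is then admissible. These terms of the sum gain a factor $2^{-S/8}$, which gives the second claim. ∎

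## 6. Proof of Theorem A

By density and Fatou's lemma, we may take $f$ bounded with compact support.

### 6.1. A single scale

Let $\epsilon=1/(3d+7)$ and $\gamma=\epsilon/4$. Part (ii) below is a single-scale version of Seeger's argument [Se].

**Lemma 8.** *Let $\mathsf k(y)=K(y)\zeta(|y|)$, with $\zeta$ supported in $[\frac1{32},\frac18]$. Let $I$ be a unit cube, and let $\chi$ be a function on $I$ with supremum and Lipschitz constant $O(1)$. Suppose $b\in L^2(I)$ and $E_I^sb=0$.*

(i) *If $\zeta$ has total variation $O(1)$, then $\|\mathsf k*(\chi b)\|_2\lesssim2^{-\epsilon s}\|b\|_2$.*

(ii) *If $\zeta$ is a fixed smooth function, then also $\|\mathsf k*(\chi b)\|_2\lesssim2^{-\epsilon s}\|b\|_{(s)}$.*

*Proof.* Put $\delta=2^{-2\epsilon s}\ge2^{-s}$ and $g=\chi b$. Cancellation on the depth $s$ subcubes gives $|\hat g(\xi)|\lesssim2^{-s}(1+|\xi|)\|b\|_1$. Hence
$$\int_{|\xi|\le\delta^{-3}}|\hat{\mathsf k}\hat g|^2\lesssim4^{-s}\delta^{-3d-6}\|b\|_1^2=\delta\|b\|_1^2 .$$
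It remains to consider $|\xi|>\delta^{-3}$. Radial integration by parts gives
$$|\hat{\mathsf k}(\xi)|\lesssim\int_{S^{d-1}}\min(1,|\theta\cdot\xi|^{-1})\,d\theta\lesssim|\xi|^{-1/2},$$
and (i) follows.

For (ii), take a maximal $\delta$-separated set $\{\theta_\mu\}\subset S^{d-1}$. Split $\mathsf k=\sum_\mu\mathsf k_\mu$ into $O(\delta^{1-d})$ sectors, with the directions in $\mathsf k_\mu$ within $\delta$ of $\theta_\mu$. Each $\mathsf k_\mu$ is bounded and supported in a tube of length $O(1)$ and radius $O(\delta)$. Any translate of this tube meets depth $s$ subcubes of total measure $O(\delta^{d-1})$. Hence
$$\|\mathsf k_\mu*g\|_2^2\le\|\mathsf k_\mu*g\|_\infty\|\mathsf k_\mu*g\|_1\lesssim\delta^{2(d-1)}\|b\|_{(s)}^2 .$$
For each $\xi$, only $O(\delta^{2-d})$ indices satisfy $|\theta_\mu\cdot\xi|\le2\delta|\xi|$. By repeated radial integration by parts, the remaining $\hat{\mathsf k}_\mu(\xi)$ sum to $O((\delta|\xi|)^{-d})$. Cauchy–Schwarz now gives
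$$\int_{|\xi|>\delta^{-3}}|\hat{\mathsf k}\hat g|^2\lesssim\delta^{2-d}\sum_\mu\|\mathsf k_\mu*g\|_2^2+\delta^d\|b\|_1^2\lesssim\delta\|b\|_{(s)}^2.\qquad∎$$

### 6.2. Long and short variation

We use the usual splitting; see [JSW]. Put $r_k=2^{-k}/32$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. Define
$$K_k(y)=K(y)\big(\psi(|y|/r_k)-\psi(|y|/r_{k-1})\big).$$
Let $\mathsf v_kf(x)$ be the $2$-variation of $t\mapsto T_{t,\infty}f(x)$ over $[r_k,2r_k]$.

The sum $\sum_{k\le n}K_k*f$ is an average of $T_{t,\infty}f$ over $t\in[r_n,2r_n]$, so it differs from each of these values by at most $\mathsf v_nf$. Consequently
$$V_rf\lesssim\operatorname{Var}_r(K_k*f)+\Big(\sum_k(\mathsf v_kf)^2\Big)^{1/2}.\tag{15}$$

We use the $3^d$ dyadic grids
$$\mathcal D^\alpha_k=\{2^{-k}([0,1)^d+m+(-1)^k\alpha/3):m\in\mathbb Z^d\},\qquad\alpha\in\{0,1,2\}^d.$$
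For each $k$, the concentric thirds of all these cubes tile $\mathbb R^d$. Mollifying their indicators gives a smooth partition of unity $(\chi_I)$ at each scale, with $\chi_I$ supported in the concentric half $\frac12I$.

### 6.3. Long variation

Take $\phi\in C_c^\infty(B(0,1/8))$ with $\int\phi=1$, and put $\phi_k=2^{kd}\phi(2^k\cdot)$. For $I\in\mathcal D_k^\alpha$ and $j\ge1$ define
$$T_{I,0}f=K_k*\big(\chi_I\,(f-\phi_k*f)\big),\qquad T_{I,j}f=K_{k+j}*\big(\chi_I\,((\phi_{k+1}-\phi_k)*f)\big).$$
By telescoping,
$$K_n*f=\sum_{j\ge0}\sum_\alpha\sum_{I\in\mathcal D^\alpha_{n-j}}T_{I,j}f .$$
We claim that $(c2^jT_{I,j})_{I\in\mathcal D^\alpha}$ is regular, with $c=c(d)>0$. By scaling, take $k=0$. The kernels are supported in $I\times I$, and $T_{I,j}1_I=T_{I,j}^*1_I=0$.

For $j=0$ the kernel is bounded. If $E_I^sb=0$, then $\|\phi*b\|_\infty\lesssim2^{-s}\|b\|_1$. Thus
$$\|T_{I,0}b\|_2\lesssim\|K_0*(\chi_Ib)\|_2+2^{-s}\|b\|_1,\qquad\|T_{I,0}^*b\|_2\lesssim\|K_0(-\,\cdot)*b\|_2,$$
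and (14) follows from Lemma 8.

For $j\ge1$ the kernel is
$$\int K_j(z)\,\chi_I(x-z)\,(\phi_1-\phi_0)(x-z-y)\,dz.$$
The function $K_j$ has mean zero, $L^1$ norm $O(1)$, and support in $|z|\le2^{-j}$. So this kernel and its gradient are $O(2^{-j})$. When $E_I^sb=0$, both $T_{I,j}b$ and $T_{I,j}^*b$ therefore have $L^2$ norm $O(2^{-j-s}\|b\|_1)$. This proves the claim.

Applying Proposition 7 and summing over $j$ and $\alpha$,
$$\|\operatorname{Var}_r(K_k*f)\|_{L^2(w)}\lesssim A^{1/2}W\|f\|_{L^2(w)}.\tag{16}$$

If $\Omega$ has Lipschitz constant at most $L$, with $L\ge2$, then the second part of Proposition 7 applies. Since $T_\Omega^\sharp f\lesssim\operatorname{Var}_3(K_k*f)+Mf$ and $\|M\|_{L^2(w)}\lesssim A$ by [Bu], we obtain in that case
$$\|T^\sharp_\Omega\|_{L^2(w)}\lesssim A\min(A,\log L)^{1/2}.\tag{17}$$

### 6.4. Short variation

Let $I$ have side $2^{-k(I)}$. On $\frac12I$, the function $\mathsf v_{k(I)}f$ depends only on
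$$1_I(f-\langle f\rangle_I)=\sum_{S=1,2,4,\dots}\Delta_I^Sf,\qquad\Delta_I^S=E_I^S-E_I^{\lfloor S/2\rfloor}.$$
So the last term of (15) is at most the sum, over $\alpha$ and $S$, of
$$G_Sf=\Big(\sum_{I\in\mathcal D^\alpha}1_I\,(\mathsf v_{k(I)}\Delta_I^Sf)^2\Big)^{1/2}.$$
We check the two hypotheses of Lemma 1.

*Weighted bound.* Write $f=g\sigma$, and let $d_I=\langle g\rangle_L^\sigma-\langle g\rangle_I^\sigma$ on each depth $S$ subcube $L$ of $I$. By the size of $K$ and (1),
$$\mathsf v_{k(I)}\Delta_I^Sf\lesssim\big\langle|E_I^Sf-\langle f\rangle_I|\big\rangle_I\le\langle|d_I|\sigma\rangle_I+2|\langle g\rangle_I^\sigma|\,\langle\sigma\rangle_I\sqrt{h_I^S}.$$
We have $\langle|d_I|\sigma\rangle_I^2w(I)\le A\|d_I\|^2_{L^2(\sigma)}$ and $\sum_I\|d_I\|^2_{L^2(\sigma)}\le S\|g\|^2_{L^2(\sigma)}$. The second term is controlled by (4) and (F2). Hence $\|G_S\|_{L^2(w)}\lesssim(ASW)^{1/2}$.

*Unweighted bound.* Let $|I|=1$, $b\in L^2(I)$ and $E_I^sb=0$. Divide $[r_0,2r_0]$ into $n$ equal intervals $[t_{i-1},t_i]$, with corresponding annuli $\mathcal A_i$. Then
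$$\mathsf v_0b\lesssim\sum_i|T_{t_{i-1},t_i}b|+\Big(\sum_i(1_{\mathcal A_i}*|b|)^2\Big)^{1/2}.$$
By Cauchy–Schwarz, the last term is $O(n^{-1/2}\|b\|_2)$ pointwise. By Lemma 8(i), the first has $L^2$ norm $O(n2^{-\epsilon s}\|b\|_2)$. Taking $n\approx2^{\epsilon s/2}$ gives $\|\mathsf v_0b\|_{L^2(I)}\lesssim2^{-\epsilon s/4}\|b\|_2$. Since $\sum_I\|\Delta_I^Sf\|_2^2\le S\|f\|_2^2$, we get $\|G_S\|_{L^2}\lesssim S2^{-\epsilon S/8}$.

Lemma 1 now gives $\sum_S\|G_S\|_{L^2(w)}\lesssim A^{1/2}W$. With (15) and (16), this proves Theorem A. ∎

## 7. Proof of Theorem B

We concentrate $w$ and its dual weight near two interlaced lattices. The directions joining these lattices form a very small set, on which a bounded $\Omega$ can be prescribed freely.

### 7.1. The kernel

For an integer $t$ let
$$\Theta_t=\bigcup_{n\in\mathbb Z^d,\ 0<|n|_\infty\le2^{t+1}}\Big\{\theta\in S^{d-1}:\Big|\theta-\frac n{|n|}\Big|<2^{-4t}\Big\}.$$
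Its normalized surface measure is $\lesssim2^{dt-4(d-1)t}\le2^{-2t}$. Choose $t_0=t_0(d)$ so large that $\Theta=\bigcup_{t\ge t_0}\Theta_t$ has measure $|\Theta|\le1/2$, and set
$$\Omega=1_\Theta-|\Theta|.$$
This function is even and has mean zero. Fix a large $t$. The pointwise estimate (20) below uses only that
$$|\Omega|\le1,\qquad\Omega\ge\tfrac12\ \text{ on }\Theta_t.\tag{18}$$

### 7.2. The test function

Fix an integer $m\ge1$, and put $N=tm$ and $\kappa=2^{-5t}$. Let $\mathcal Q_1=\{[0,1)^d\}$. For $j=1,\dots,m$, split each cube of $\mathcal Q_j$ into $2^{dt}$ congruent *cells of generation $j$*, of side $\ell_j$. In each such cell $c=z+[0,\ell_j)^d$ mark the points
$$y_c=z+\tfrac14\ell_j(1,\dots,1),\qquad x_c=z+\tfrac34\ell_j(1,\dots,1).$$
Let $\mathcal Q_{j+1}$ consist of the cubes $Q(c)=y_c+[0,\kappa\ell_j)^d$. All these cubes and cells are dyadic. Let $F$ be the union of the cubes of $\mathcal Q_{m+1}$.

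Put $r_c=\ell_j/16$ and $D_c=B(x_c,r_c)$. The dilates $3D_c$, over all generations, are pairwise disjoint and do not meet $F$. Define
$$v(x)=\max\Big(1,\ \frac1t\Big(\frac{|x-x_c|}{r_c}\Big)^{-d+1/t}\Big)\quad\text{on }3D_c,$$
and $v=1$ elsewhere. Then $v=1$ outside the balls $D_c$. Since $\kappa^{1/t}=2^{-5}$,
$$\int_{\kappa D_c}v\approx\int_{D_c}v\approx|c|.\tag{19}$$
Let $f=v\sum_c1_{\kappa D_c}$. We claim that
$$T_\Omega f(y)\gtrsim tm\qquad(y\in F).\tag{20}$$

Let $Q_j\in\mathcal Q_j$ and the generation $j$ cell $c_j$ contain $y$. For a generation $j$ cell $c\subset Q_j$ we have $y_{c_j}-x_c=\frac12\ell_jn$, where $n$ has odd integer coordinates and $|n|_\infty\le2^{t+1}$. For $x\in\kappa D_c$, the direction of $y-x$ is within $O(\kappa)$ of $n/|n|$, so it lies in $\Theta_t$. Each coordinate of $n$ runs through $2^t$ consecutive odd integers, including $-1$. By (18) and (19), these cells contribute $\gtrsim\sum_n|n|^{-d}\approx t$ for each $j$.

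The rest of $f$ lies in the cubes $Q(c)$, where $c\subset Q_j$ has generation $j$ and $c\ne c_j$. By (19), $\int_{Q(c)}f\lesssim|Q(c)|=\kappa^d|c|$. Also $\operatorname{dist}(y,Q(c))\approx|y_{c_j}-y_c|$. So the rest contributes $O(\kappa^dtm)$, which proves (20) for large $t$.

### 7.3. The weight

For $1\le p<\infty$ set
$$u=(M1_F)^{1-1/N}+N1_F,\qquad w=u\,v^{1-p}.$$
The Coifman–Rochberg theorem [CR] states that $[(M\mu)^\vartheta]_{A_1}\le C_d/(1-\vartheta)$ for $0<\vartheta<1$. Since $M1_F\le(M1_F)^{1-1/N}$, it gives $[u]_{A_1}\lesssim N$. Applied to a point mass, it also gives $[\,|x|^{-d+1/t}]_{A_1}\lesssim t$.

The set $F$ has density $\delta_j=\kappa^{d(m+1-j)}$ in each generation $j$ cell, and does not meet any other dyadic cube of side $\ell_j$. If $c$ has generation $j$, a cube meeting both $2D_c$ and $F$ has side $\gtrsim\ell_j$. Hence $M1_F\approx\delta_j$ on $2D_c$. As $\delta_j^{-1/N}\le2^{5d}$,
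$$u\approx\delta_j\quad\text{on }2D_c.\tag{21}$$

For $p>1$ and any cube $Q$,
$$\langle w\rangle_Q\langle w^{1-p'}\rangle_Q^{p-1}\le\frac{\langle u\rangle_Q}{\operatorname{ess\,inf}_Qu}\Big(\frac{\langle v\rangle_Q}{\operatorname{ess\,inf}_Qv}\Big)^{p-1}.$$
There are two cases.

* If $Q$ meets a ball $D_c$ with $r_c\ge\operatorname{diam}Q$, then $Q\subset2D_c$. The first ratio is $O(1)$ by (21), and the second is $O(t)$.
* Otherwise, all balls $D_c$ meeting $Q$ lie in a fixed dilate of $Q$. The second ratio is $O(1)$ by (19), and the first is $O(N)$.

Thus
$$[w]_{A_p}\lesssim N+t^{p-1}.\tag{22}$$

By (19) and (21),
$$\|f\|_{L^p(w)}^p=\sum_c\int_{\kappa D_c}uv\approx\sum_{j=1}^m\ \sum_{c\text{ of generation }j}\delta_j|c|=m|F|.$$
On the other hand $w(F)\ge N|F|$. So (20) gives, for every $p\ge1$,
$$\|T_\Omega\|_{L^p(w)\to L^{p,\infty}(w)}\gtrsim tm\,(N/m)^{1/p}=N\,t^{1/p}.\tag{23}$$

### 7.4. Conclusion

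*Part 1.* For $p\ge2$ take $m=\lceil t^{p-2}\rceil$, so that $N\approx t^{p-1}$. Then (22) and (23) give the claim. The case $p<2$ follows by duality: $T_\Omega$ is self-adjoint, $[w^{1-p}]_{A_p}=[w]_{A_{p'}}^{p-1}$, and
$$\frac1{p-1}\Big(1+\frac1{p'(p'-1)}\Big)=1+\frac1{p(p-1)}.$$

*Part 2.* Take $p=m=1$ in (23). Then $w=u$ and $N=t$.

*Part 3.* Take $m=1$, and write $f_t=f$ and $g_t=\kappa^{-d}1_F$. By (20), $\langle T_\Omega f_t,g_t\rangle\gtrsim t$. We may truncate $f_t$ at a large height to make it bounded without affecting this.

A cube $Q$ meeting both supports has side $\gtrsim\ell_1$, so $\langle f_t\rangle_Q$ and $\langle g_t\rangle_Q$ are $O(\min(1,|Q|^{-1}))$. If $1\le s\le2$ and $s'\ge t$, then $\langle g_t^s\rangle_Q^{1/s}\le2^{5d}\langle g_t\rangle_Q^{1/s}$. Hence
$$\langle f_t\rangle_Q\langle g_t^s\rangle_Q^{1/s}\lesssim\inf_{x\in Q}(1+|x|)^{-3d/2},$$
and every $(1,s)$ sparse form of $(f_t,g_t)$ is $O(1)$. For $s=1$, let $t\to\infty$. For $s>1$ close to $1$, take $t=\lfloor s'\rfloor$. ∎

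## 8. Proof of Theorem C

Let $\Omega^{(n)}$ be the spherical convolution of $\Omega$ with a standard mollifier of radius $2^{-2^n}$. It has mean zero and Lipschitz constant $O(2^{2^n})$, and $\|\Omega-\Omega^{(n)}\|_\infty\lesssim2^{-n\beta}$. Apply (17) to constant multiples of $\Omega^{(0)}$ and of $2^{n\beta}(\Omega^{(n)}-\Omega^{(n-1)})$, for which $\log L\lesssim2^n$. This gives
$$\|T_\Omega^\sharp\|_{L^2(w)}\lesssim[w]_{A_2}\sum_{n\ge0}2^{-n\beta}\min([w]_{A_2},2^n)^{1/2},$$
and the three upper bounds follow.

For the negative statements, let $\Omega_t$ be the function $(1-2^{4t}\operatorname{dist}(\cdot,\Theta_t))_+$ minus its mean. For large $t$ it satisfies (18), and $\|\Omega_t\|_{\mathcal C_\beta}\lesssim t^\beta$.

Let $w_t$ be the weight of Section 7 with $p=2$ and $m=1$, so that $[w_t]_{A_2}\lesssim t$. By (23), the continuous seminorms $\Omega\mapsto\|T_\Omega\|_{L^2(w_t)}$ on $\mathcal C_\beta$ have norm $\gtrsim t^{3/2-\beta}$. By the uniform boundedness principle, some $\Omega\in\mathcal C_\beta$ satisfies
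$$\|T_\Omega\|_{L^2(w_t)}\ge t^{3/2-\beta}/\log t$$
for infinitely many $t$. So the exponent $3/2-\beta$ is optimal.

Likewise, the continuous functionals $\Omega\mapsto\langle T_\Omega f_t,g_t\rangle$ on $\mathcal C_\beta$ have norm $\gtrsim t^{1-\beta}$. If $\beta<1$, they are unbounded at some $\Omega\in\mathcal C_\beta$. The $(1,1)$ sparse forms of $(f_t,g_t)$ are uniformly bounded, so this $T_\Omega$ has no $(1,1)$ sparse bound. ∎
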